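\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{Rq}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}
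\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[From (CM) to the Vlasov equation]{From the Calogero--Moser derivative NLS equation to the Vlasov equation: the zero dispersion limit for general data and forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the zero--dispersion limit of the Calogero--Moser derivative NLS equation for data that may oscillate with the dispersion parameter and need not lie in the Hardy space. External, Hartree and Poisson forces are allowed. The limit is described by a density $f$ on phase space which obeys the exclusion principle $0\le f\le1$ and solves the Vlasov equation, before and after wave breaking. In the defocusing case this holds for all times, and every integrable $f$ with $0\le f\le 1$ occurs. For WKB data, $f$ is the indicator function of a moving domain. We infer that, at every time and near almost every point, the defocusing solution is close to an explicit multi--phase wave, whose parameters are those predicted by Whitham's modulation theory.
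\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the \textit{Calogero--Moser derivative nonlinear Schr\"odinger equation} with a small dispersion $0<\eps\le1$ and a potential,
\begin{equation}\label{CM}\tag{CM--$\eps$}
 i\p_tu+\eps\,\p_x^2u-2\kappa\,D\Pi(|u|^2)\,u=\frac1\eps\,\Phi[|u|^2]\,u\,,\qquad x\in\R\,.
\end{equation}
Here $D=-i\p_x$, and $\Pi=\one_{[0,\infty)}(D)$ is the Szeg\H{o} projector onto the Hardy space $L^2_+(\R)$. The equation is defocusing for $\kappa=1$ and focusing for $\kappa=-1$. The real potential has an external and a self--consistent part:
\[
 \Phi[\rho](x)=\int_0^x\big(V'+w'*\rho\big)\,,\qquad V'\in W^{1,\infty}(\R)\,,\quad w'-\lambda\sgn\in W^{1,\infty}(\R)\,,
\]
for some $\lambda\in\R$. The choice $w=\lambda|x|$ is the Poisson interaction. By a \textit{solution} on an interval $I$ we mean a weakly continuous, locally bounded map $u:I\to H^1(\R)$ satisfying \eqref{CM} in distributions.

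When $\Phi=0$ the equation has a Lax pair \cite{GL22}. It is then globally well--posed in $L^2_+(\R)$, under the condition $\|u_0\|_{L^2}^2<2\pi\eps$ in the focusing case, and its solution is given by an explicit formula \cite{KLV23}. Above this threshold focusing solutions can blow up \cite{KKK24}. The defocusing equation models envelopes of internal waves \cite{Pe95}, and the focusing one is a hydrodynamic description of Calogero--Moser particles \cite{ABW09}. For general $V$ and $w$ the spectrum of the Lax operator is not conserved, and no solution formula is known.

\smallskip
Badreddine \cite{Ba24} used the explicit formula to compute the weak limit of $u^\eps$ as $\eps\to0$, for $\Phi=0$ and a datum in $L^2_+\cap L^\infty$ independent of $\eps$. She expressed it through the branches of a multivalued solution of the Burgers equation. This leaves open the limit of the density $|u^\eps|^2$ and the shape of the oscillations created by the shock. It also leaves open the usual semiclassical problem, that of WKB data $q\,e^{iS/\eps}$.

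To see what should be expected, insert $u=\sqrt\rho\,e^{iS/\eps}$ in \eqref{CM}. At leading order,
\[
 \p_t\rho+\p_x(2\rho\,\p_xS+\kappa\rho^2)=0\,,\qquad \p_tS+(\p_xS)^2+\Phi=0\,.
\]
Hence both $\xi=\p_xS$ and $\xi=\p_xS+\kappa\rho$ solve the forced Burgers equation
\begin{equation}\label{Burgers}
 \p_t\xi+2\xi\,\p_x\xi=-\Phi'\,.
\end{equation}
Equivalently, the indicator function of the region between these two curves solves
\begin{equation}\label{Vlasov}\tag{V}
 \p_tf+2\xi\,\p_xf-\Phi[\rho_f]'\,\p_\xi f=0\,,\qquad \rho_f:=\int_\R f\,d\xi\,.
\end{equation}
Solutions of \eqref{Burgers} break, while those of the Vlasov equation \eqref{Vlasov} continue. We prove that \eqref{Vlasov} governs the limit after breaking as well, and for general data.

\smallskip
We first need to attach a function $f$ to a wave function. The Wigner measure is not the right object, since for WKB data it equals $\rho\,\delta(\xi-S')$. We replace the momentum $\eps D$ in its definition by the Lax operator. For $u\in H^1(\R)$ let
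\begin{equation}\label{Omega}
 L=\eps D+\kappa\,u\Pi\bar u\,,\qquad \Omega^\eps_u(k,\eta)=\ps{e^{i(kX+\eta L)}u}{u}\,,\qquad (k,\eta)\in\R^2,
\end{equation}
where $X$ is multiplication by $x$, all operators act on $L^2(\R)$, and $\ps gh=\int g\bar h$. Below, $\eps$ runs through a sequence tending to $0$. We say that $(u^\eps)\subset H^1$ \textit{has the phase density} $f\in L^1(\R^2)$ if
\[
 \Omega^\eps_{u^\eps}(k,\eta)\longrightarrow\widehat f(k,\eta):=\iint e^{i(kx+\eta\xi)}f\,dx\,d\xi\qquad\text{locally uniformly on }\R^2.
\]
Taking $\eta=0$, we see that $|u^\eps|^2\to\rho_f$ narrowly, that is, against bounded continuous functions. We call $(u^\eps)$ \textit{tight} if it is bounded in $L^2$ and the spectral measures of $X$ and of $L$ in the vector $u^\eps$ are tight. For a bounded sequence this holds as soon as the measures $|u^\eps|^2dx$ are tight and $\|\eps\p_xu^\eps\|_{L^2}+\|u^\eps\|_{L^6}$ is bounded.

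\begin{theorem}[Exclusion principle]\label{thm:Pauli}
\leavevmode
\begin{enumerate}
\item[(i)] Every tight sequence has a subsequence with a phase density. Every phase density satisfies $0\le f\le1$.
\item[(ii)] Let $S$ be real and Lipschitz, and let $q^\eps\in H^1$ be bounded in $L^\infty$ with $q^\eps\to q$ in $L^2$. Then $q^\eps e^{iS/\eps}$ has the phase density $\one_{\cD}$, where
\[
 \cD=\big\{(x,\xi)\,;\ \xi\text{ lies between }S'(x)\text{ and }S'(x)+\kappa|q(x)|^2\big\}\,.
\]
\item[(iii)] If $\kappa=1$, every $f\in L^1(\R^2)$ with $0\le f\le1$ is a phase density.
\end{enumerate}
\end{theorem}

Our main theorem gives the evolution of this density.

\begin{theorem}[Zero--dispersion limit]\label{thm:Vlasov}
Let $u^\eps$ be solutions of \eqref{CM} on an interval $I\ni0$, whose initial data have a phase density $f_0$. Along a subsequence, $u^\eps(t)$ has a phase density $f(t)$ for every $t\in I$, and $f$ is a narrowly continuous solution of \eqref{Vlasov} in distributions, with $0\le f\le1$ and $f(0)=f_0$. In particular,
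\[
 |u^\eps(t)|^2\longrightarrow\int_\R f(t,\cdot,\xi)\,d\xi\qquad\text{narrowly, for every }t\in I\,.
\]
If $\lambda=0$, or if $f_0$ vanishes for large $|\xi|$, such a solution of \eqref{Vlasov} is unique, it is transported by a bi--Lipschitz characteristic flow, and the whole sequence converges.

In the defocusing case, every $H^1$ datum has a solution on $I=\R$.
\end{theorem}

We turn to the oscillations. Let $K=\bigcup_{j=0}^N[\alpha_j,\beta_j]$, with $\alpha_0<\beta_0<\dots<\alpha_N<\beta_N$. Define the column vector $\gamma=(\gamma_j)$, $\gamma_j>0$, and two matrices by
\begin{equation}\label{gamma}
 \prod_{j=0}^N\frac{\beta_j-z}{\alpha_j-z}=1+\sum_{j=0}^N\frac{\gamma_j^2}{\alpha_j-z}\,,\qquad \sA=\operatorname{diag}(\alpha_j)\,,\qquad\sB=\sA+\gamma\gamma^T.
\end{equation}
The eigenvalues of $\sB$ are the $\beta_j$. Let $(b_j)$ be corresponding real unit eigenvectors, and let $(e_j)$ be the canonical basis. For $\theta\in\T^{N+1}$ put
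\begin{equation}\label{profile}
 \Theta_\theta=\sum_{j=1}^Ne^{i\theta_j}\,e_jb_{j-1}^T\,,\qquad U_K(\theta)=e^{i\theta_0}\,\gamma^T(1-\Theta_\theta)^{-1}e_0\,.
\end{equation}
The inverse exists, as we check in Section~\ref{sec:waves}. The \textit{multi--phase waves} attached to $K$ form the set
\[
 \cT(K)=\big\{y\mapsto U_K(\theta+y\mathbf k)\,;\ \theta\in\T^{N+1}\big\}\,,\qquad \mathbf k=(\alpha_0,\,\alpha_1-\beta_0,\dots,\,\alpha_N-\beta_{N-1})\,.
\]
We also set $\cT(\emptyset)=\{0\}$. For $N=0$ these are the plane waves $\sqrt{\beta_0-\alpha_0}\,e^{i(\theta_0+\alpha_0y)}$. For $N=1$ they have, up to a plane wave factor, the form of the periodic traveling waves of \cite{Ba23}. Multi--phase solutions of the free equation were constructed in \cite{Ma00,ABW09}.

\begin{theorem}[Local structure]\label{thm:waves}
Let $\kappa=1$. Assume that $(u^\eps)$ has the phase density $f$ and that $\|Lu^\eps\|_{L^2}$ is bounded. Let $\cO\subset\R$ be a measurable set such that, for $x\in\cO$, $f(x,\cdot)=\one_{K_x}$ a.e., where $K_x$ is a finite union of intervals. Then, for every $\ell>0$,
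\begin{equation}\label{local}
 \inf_{U\in\cT(K_x)}\ \sup_{|y|\le\ell}\,\big|u^\eps(x+\eps y)-U(y)\big|\longrightarrow0
\end{equation}
in measure with respect to $x$, on bounded subsets of $\cO$.
\end{theorem}

Together, the three theorems describe the dispersive shock waves of WKB data.

\begin{corollary}[Modulation theory for all times]\label{cor}
Let $\kappa=1$, $q\in H^1$, $S'\in W^{1,\infty}$, and let $u^\eps$ be any global solution of \eqref{CM} with datum $q\,e^{iS/\eps}$. For every $t\in\R$, $u^\eps(t)$ has the phase density $\one_{\cD_t}$, where $\cD_t$ is the image of $\cD$ under the characteristic flow of \eqref{Vlasov}. Almost every vertical section $K_x$ of $\cD_t$ is a finite union of intervals, and $u^\eps(t)$ satisfies \eqref{local} locally in measure on $\R$. The density $|u^\eps(t,x)|^2$ converges narrowly to the length $|K_x|$. It converges in $L^1$ on the set where $K_x$ is empty or a single interval.
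\end{corollary}

\begin{Rq}
The endpoints of $K_x$ are the branches of the two multivalued solutions of \eqref{Burgers}, with the force generated by the limiting density. So \eqref{Burgers} is the Whitham system of the problem, for any number of phases. We do not determine the phases $\theta$.
\end{Rq}

\begin{Rq}
Take $\kappa=1$, $\Phi=0$ and $S=0$. Suppose that $q(x)\ne0$ and that the roots $y_0<\dots<y_{2N}$ of $y+2t|q(y)|^2=x$ are simple. The endpoints of $K_x$ are $\alpha_0=0$ and the numbers $|q(y_j)|^2$, so
\[
 |K_x|=\sum_{j=0}^{2N}(-1)^j|q(y_j)|^2\,,\qquad\gamma_0=\prod_{j=0}^{2N}|q(y_j)|^{(-1)^j}\,.
\]
The sum is the limit of the density. The product is the modulus of the weak limit found in \cite{Ba24}. Here it appears as the modulus of the average of $U_K$ over $\theta_1,\dots,\theta_N$.
\end{Rq}

\begin{Rq}
In the focusing case any fixed mass exceeds $2\pi\eps$ for small $\eps$, so existence on $I$ is a hypothesis of Theorem~\ref{thm:Vlasov}. It holds, for instance, for the multi--solitons of \cite{GL22}, whatever their number. In both cases, uniqueness for \eqref{CM} is neither claimed nor needed.
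\end{Rq}

\medskip
\noindent\textbf{Related works.}
\textit{Integrable equations.} Weak limits after breaking go back to Lax and Levermore \cite{LL83} for KdV, and to \cite{JLM99} for the defocusing cubic NLS equation. The oscillations of KdV were resolved in \cite{DVZ97}. For the Benjamin--Ono equation, the weak limit is computed in \cite{MX11,Ge23}. The multi--phase waves of \cite{DK91} are obtained in \cite{BGGM24}, with their phases, for rational data; see also the survey \cite{GGM26}. These works rest on an exact solution of the Cauchy problem, which is not available for \eqref{CM}.

\textit{Calogero particles.} A kinetic equation with a force term was proposed and tested in \cite{BKMC21}. Bulchandani and Essler \cite{BE26} introduced a Weyl--ordered Wigner function of the position and Lax matrices, and showed that it satisfies the free transport equation exactly. The harmonic trap is treated in \cite{Sa26}. Definition \eqref{Omega} is the continuum counterpart of their function. For a non--affine force the equation no longer closes, and Lemma~\ref{lem:order} is what closes it in the limit.

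\textit{Almost commuting operators.} The commutator $[X,L]$ has rank one up to $O(\eps)$. For bounded self--adjoint operators with a rank--one commutator, Pincus \cite{Pi68} constructed a principal function with values in $[0,1]$. It computes traces of commutators through the Helton--Howe formula \cite{HH73}. Our $f$ is an asymptotic principal function, and Section~\ref{sec:Pauli} adapts these ideas, with complete proofs.

\textit{Schr\"odinger--Poisson.} Without the Calogero--Moser term, Vlasov--Poisson is derived in \cite{LP93} from mixed states. For pure states in one dimension one gets measure solutions along subsequences \cite{ZZM02}, and such solutions need not be unique \cite{MMZ94}. In our setting the bound $f\le1$ gives a unique limit for a single wave function.

\section{The phase density and the exclusion principle}\label{sec:Pauli}

In this section we prove parts (i) and (ii) of Theorem~\ref{thm:Pauli}. We begin with the commutation relations. Fix $u\in H^1$, write $\|\cdot\|$ for the $L^2$ norm and the operator norm, and set
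\[
 M=\|u\|^2,\quad T=u\Pi\bar u\,,\quad P=\tfrac1{2\pi}\ps\cdot u\,u\,,\quad\omega(Y)=\ps{Yu}u\,,\quad\Sigma=\{g\in H^1;\,xg\in L^2\}\,.
\]
Since $[X,\Pi]g=\frac i{2\pi}\int g$, we have $[X,T]=iP$. Thus $T$ is bounded on $L^2$ and on $\Sigma$, and
\begin{equation}\label{XL}
 [X,L]=i(\eps+\kappa P)
\end{equation}
as forms on $\Sigma$. For $a=(k,\eta)$ and $b=(k',\eta')$ put
\[
 A_a=kX+\eta L\,,\qquad W(a)=e^{iA_a}\,,\qquad\sigma(a,b)=k\eta'-\eta k'\,,\qquad\chi(a,b)=e^{-i\eps\sigma(a,b)/2}\,.
\]
The operator $A_a$ is a perturbation of $kX+\eta\eps D$ which is bounded on $L^2$ and on $\Sigma$. So it is self--adjoint with core $\Sigma$, and $s\mapsto W(sa)$ is a strongly continuous group on $\Sigma$. As the core is common, $W(a)$ is strongly continuous on $L^2$ with respect to $a$. Differentiating $\ps{A_bW(sa)g}{W(sa)h}$ for $g,h\in\Sigma$, we get from \eqref{XL}
\begin{equation}\label{comm}
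 [A_b,W(sa)]=\sigma(a,b)\int_0^sW((s-r)a)\,(\eps+\kappa P)\,W(ra)\,dr\qquad\text{on }\Sigma\,.
\end{equation}
In particular $\|W(a)\|_{\Sigma\to\Sigma}\le C(1+|a|)$, where $C$ depends on $\eps$ and $\|u\|_{H^1}$.

\begin{lemma}\label{lem:product}
We have $W(a)W(b)=\chi(a,b)W(a+b)+Q(a,b)$, where $Q(a,b)$ has trace norm at most $M|\sigma(a,b)|/4\pi$.
\end{lemma}

\begin{proof}
Write $\sigma=\sigma(a,b)$. By \eqref{comm}, $Y(s)=W(sa)W(sb)$ satisfies on $\Sigma$
\[
 Y'=i(A_{a+b}-\eps\sigma s)Y-i\kappa\sigma\int_0^sW((s-r)a)PW(ra)W(sb)\,dr\,.
\]
Apply Duhamel's formula on $[0,1]$, and recall that $P$ has trace norm $M/2\pi$.
\end{proof}

Thus $\|W(a)W(b)-W(a+b)\|\le C|\sigma(a,b)|$, with $C$ depending only on a bound for $M$. Writing $\Omega=\Omega_u^\eps$, we deduce
\begin{equation}\label{equi}
\begin{aligned}
 \|(W(b)-1)W(a)u\|&\le\|(W(b)-1)u\|+C|\sigma(a,b)|\,,\\
 |\Omega(a+b)-\Omega(a)|&\le C\|(W(b)-1)u\|+C|\sigma(a,b)|\,.
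\end{aligned}
\end{equation}
Moreover $\|(W(b)-1)u\|^2=2\re(\Omega(0)-\Omega(b))$. So, for bounded masses, equicontinuity of the functions $\Omega$ at $0$ along the two axes implies their equicontinuity on compact sets.

The remainder $Q$ is not small as $\eps\to0$. The next lemma, which is the key step, shows that a particular reordering nevertheless costs only $O(\eps)$.

\begin{lemma}[Reordering]\label{lem:order}
Let $J(a,b)=\int_0^1\omega\big(W(ra)W(b)W((1-r)a)\big)\,dr$. Then
\[
 |J(a,b)-\Omega(a+b)|\le2\eps M\,|\sigma(a,b)|\,.
\]
\end{lemma}

\begin{proof}
The case $\sigma:=\sigma(a,b)=0$ is trivial. In general, we compute the quantity
\[
 \mathfrak c(a,b):=\tr Q(a,b)-\tr Q(b,a)
\]
in two ways.

Let $P_a=\int_0^1W((1-r)a)PW(ra)\,dr$ and $Z(s)=W((1-s)b)W(a)W(sb)$. By \eqref{comm}, $Z'=-i\eps\sigma Z-i\kappa\sigma\,W((1-s)b)P_aW(sb)$. Hence
\[
 W(a)W(b)-e^{-i\eps\sigma}W(b)W(a)=-i\kappa\sigma\int_0^1e^{-i\eps\sigma(1-s)}\,W((1-s)b)P_aW(sb)\,ds\,.
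\]
The left side equals $Q(a,b)-e^{-i\eps\sigma}Q(b,a)$, and $\tr(P_aW(b))=J(a,b)/2\pi$. Taking traces and using $|J|\le M$, we find
\begin{equation}\label{cJ}
 \Big|\mathfrak c(a,b)+\frac{i\kappa\sigma}{2\pi}J(a,b)\Big|\le\frac{\eps M\sigma^2}{2\pi}\,.
\end{equation}

Next, expand $W(a)W(b)W(c)$ by Lemma~\ref{lem:product} in the two possible ways. The multiples of $W(a+b+c)$ agree, so
\[
 \chi(a,b)Q(a+b,c)-\chi(b,c)Q(a,b+c)=W(a)Q(b,c)-Q(a,b)W(c)\,.
\]
Take the trace and sum over the cyclic permutations of $(a,b,c)$. The right sides cancel, and we are left with $\sum_{\rm cyclic}\chi(b,c)\,\mathfrak c(a,b+c)=0$. Fix $n\in\R^2$, put $h(a)=\mathfrak c(a,n-a)$, and choose $c=n-a-b$. As $h(c)=-h(a+b)$, the identity becomes, after division by $\chi(a,b)$,
\[
 h(a+b)=\chi(b,n)\,h(a)+\chi(n,a)\,h(b)\qquad\text{for all }a,b\in\R^2.
\]
By induction, $h(a)=h(a/m)\sum_{j=0}^{m-1}\chi(a/m,n)^{m-1-2j}$ for all integers $m\ge1$.

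Now return to the given pair and take $n=a+b$, so that $h(a)=\mathfrak c(a,b)$. Each term of the last sum is within $\eps|\sigma|/2$ of $1$. By \eqref{cJ} for the pair $(a/m,\,n-a/m)$ and strong continuity, $m\,h(a/m)\to-i\kappa\sigma\,\Omega(n)/2\pi$ as $m\to\infty$. Therefore
\[
 \Big|\mathfrak c(a,b)+\frac{i\kappa\sigma}{2\pi}\Omega(a+b)\Big|\le\frac{\eps M\sigma^2}{4\pi}\,.
\]
Comparison with \eqref{cJ} proves the lemma.
\end{proof}

To pass from exponentials to resolvents, let $g_z(s)=\pm ie^{-isz}\one_{\pm s<0}$ for $\pm\im z>0$. If $A$ is self--adjoint and $Y$ is bounded, then $(A-z)^{-1}=\int g_z(s)e^{isA}ds$, and so
\begin{equation}\label{Laplace}
 (A-z)^{-1}Y(A-z)^{-1}=\int_\R\p_zg_z(s)\int_0^1e^{irsA}Ye^{i(1-r)sA}\,dr\,ds\,,\qquad\p_zg_z=-is\,g_z\,.
\end{equation}
For $\zeta=x_0+i\delta$ in the upper half--plane $\C_+$, we write
\[
 p_\zeta(x)=\frac\delta{\pi|x-\zeta|^2}\,,\qquad u_\zeta(x)=\sqrt{\frac\delta\pi}\;\frac{u(x)}{x-\zeta}\,.
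\]

\begin{prop}\label{prop:exp}
Assume that $\Omega^\eps_{u^\eps}$ converges locally uniformly. Then its limit is $\widehat f$, for some $f\in L^1(\R^2)$ with $0\le f\le1$. For all $\zeta,z\in\C_+$,
\begin{equation}\label{exp}
 1+\kappa\ps{(L-z)^{-1}u^\eps_\zeta}{u^\eps_\zeta}\longrightarrow\exp\Big(\kappa\iint\frac{p_\zeta(x)f(x,\xi)}{\xi-z}\,dx\,d\xi\Big)\,.
\end{equation}
\end{prop}

\begin{proof}
The masses $\Omega^\eps_{u^\eps}(0)$ are bounded. So the limit is bounded and continuous, and equals $\widehat f$ for a real tempered distribution $f$. For non--real $\zeta,z$ put
\[
 \Gamma(\zeta,z)=\iint g_\zeta(k)g_z(\eta)\widehat f(k,\eta)\,dk\,d\eta\,,\qquad G_\zeta=(X-\zeta)^{-1},\qquad R=(L-z)^{-1}.
\]
By \eqref{Laplace}, Lemma~\ref{lem:order} and dominated convergence,
\[
 \omega(G_\zeta RG_\zeta)=\iint\p_\zeta g_\zeta(k)\,g_z(\eta)\,J\big((k,0),(0,\eta)\big)\,dk\,d\eta\longrightarrow\p_\zeta\Gamma(\zeta,z)\,.
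\]
From \eqref{XL} we get $RG_\zeta-G_\zeta R=-iRG_\zeta(\eps+\kappa P)G_\zeta R$. Since $P$ has rank one, it follows that
\begin{equation}\label{E}
 \omega(RG_\zeta G_{\zeta'})=E^\eps(\zeta)\,\omega(G_\zeta RG_{\zeta'})+O(\eps)\,,\qquad E^\eps(\zeta):=1+\frac\kappa{2\pi i}\,\omega(RG_\zeta)\,.
\end{equation}
Fix $z$. The functions $E^\eps$ are holomorphic off $\R$, and $|E^\eps-1|\le C/|\im\zeta|$. By \eqref{E} with $\zeta'=\zeta$, any limit point $E$ satisfies $\p_\zeta E=\frac\kappa{2\pi i}E\,\p_\zeta\Gamma$. As $\Gamma\to0$ when $|\im\zeta|\to\infty$, we obtain $E^\eps\to\exp(\kappa\Gamma/2\pi i)$ in both half--planes.

Let $\zeta=x_0+i\delta\in\C_+$. We have $G_\zeta-G_{\bar\zeta}=2i\delta\,G_{\bar\zeta}G_\zeta$, so \eqref{E} for the pair $(\bar\zeta,\zeta)$ gives
\[
 E^\eps(\zeta)=E^\eps(\bar\zeta)\big(1+\kappa\ps{Ru^\eps_\zeta}{u^\eps_\zeta}\big)+O(\eps)\,.
\]
Hence the left side of \eqref{exp} tends to $e^{\kappa m(z)}$, where $m(z)=(\Gamma(\zeta,z)-\Gamma(\bar\zeta,z))/2\pi i$.

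In particular $\kappa\im e^{\kappa m}\ge0$ on $\C_+$. The function $m$ is holomorphic and tends to $0$ as $\im z\to\infty$. Either $m\equiv0$, or the inequality is strict by the open mapping theorem. By connectedness, $0\le\im m\le\pi$. For $z=\xi_0+i\delta'$, on the other hand,
\[
 \frac1\pi\im m(z)=\frac1{4\pi^2}\iint e^{-i(kx_0+\eta\xi_0)}e^{-\delta|k|-\delta'|\eta|}\,\widehat f(k,\eta)\,dk\,d\eta\,.
\]
As a function of $(x_0,\xi_0)$ this tends to $f$ in distributions when $\delta,\delta'\to0$. Thus $0\le f\le1$. Testing against wide Gaussians gives $\iint f=\widehat f(0)<\infty$. Finally, by Fubini's theorem, $m(z)$ is the double integral in \eqref{exp}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pauli}, parts (i) and (ii)]
For a tight sequence, the functions $\Omega^\eps_{u^\eps}$ are equicontinuous at $0$ along the axes. Part (i) follows from \eqref{equi}, Ascoli's theorem and Proposition~\ref{prop:exp}.

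For (ii), conjugation by $e^{iS/\eps}$ turns $L$ into $\eps D+S'+\kappa q^\eps\Pi\overline{q^\eps}$, and the vector into $q^\eps$. On each element of $H^1$ these operators converge to the bounded operator $L^0=S'+\kappa q\Pi\bar q$. So they converge in the strong resolvent sense, and the sequence is tight. Let $f$ be the phase density of a subsequence. The right side of \eqref{exp} then equals $1+\kappa\ps{(L^0-z)^{-1}q_\zeta}{q_\zeta}$.

Let $x_0$ be a Lebesgue point of $q$, of $S'$ and of $x\mapsto f(x,\cdot)\in L^1(\R)$. Make the unitary change of variable $x=x_0+\delta y$, and let $\delta\to0$. Then $L^0$ tends strongly to $S'(x_0)+\kappa|q(x_0)|^2\Pi$. The vector $q_\zeta$ tends to $\pi^{-1/2}q(x_0)/(y-i)$, which lies in the kernel of $\Pi$. Therefore
\[
 \exp\Big(\kappa\int\frac{f(x_0,\xi)}{\xi-z}\,d\xi\Big)=\frac{S'(x_0)+\kappa|q(x_0)|^2-z}{S'(x_0)-z}\,.
\]
By Stieltjes inversion, $f=\one_\cD$. As the limit is unique, the whole sequence converges.
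\end{proof}

\section{Link with the Vlasov equation}

The goal is now Theorem~\ref{thm:Vlasov}. It rests on an exact identity at fixed $\eps$. Let $u$ be a solution on a compact interval containing $0$. The operators of Section~\ref{sec:Pauli} depend on $t$ through $u(t)$, and we write $\Omega(t;a)=\Omega^\eps_{u(t)}(a)$ and $\Phi=\Phi[|u|^2]$.

\begin{prop}\label{prop:evol}
The mass $M$ is conserved. Let $\eta(t)=\eta_0-2kt$ and $a(t)=(k,\eta(t))$. Then
\begin{equation}\label{evol}
 \Omega(t;a(t))=\Omega(0;a(0))-i\int_0^t\eta\int_0^1\omega\big(W(ra)\,\Phi'\,W((1-r)a)\big)\,dr\,d\tau\,,
\end{equation}
where the integrand is evaluated at time $\tau$.
\end{prop}

The equation reads $\p_tu=Bu$, where
\[
 B=-i\eps D^2-2i\kappa T_1-\frac i\eps\Phi\,,\qquad T_1g=uD\Pi(\bar ug)\,.
\]
Since $|\Phi|\le C|x|$, the operator $B$ maps $H^1$ into the dual space $\Sigma^*$, and it is skew--symmetric on $\Sigma$. The following lemma is the Lax equation of \cite{GL22,KLV23}, with the force added. It uses that $\Sigma$ is stable under multiplication by $H^1$ functions.

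\begin{lemma}\label{lem:Lax}
Let $u\in H^1$ and let $\Phi$ be Lipschitz. Set $\dot u=Bu$, $A=kX+\eta L$ and
\[
 \dot A=-2kL+\kappa\eta\,(\dot u\Pi\bar u+u\Pi\bar{\dot u})\ :\ \Sigma\to\Sigma^*.
\]
If $g,h,Ag,Ah\in\Sigma$, then $\ps{\dot Ag}h=\ps{BAg}h-\ps{Bg}{Ah}-\eta\ps{\Phi'g}h$.
\end{lemma}

\begin{proof}
Assume first that $u,g,h$ are Schwartz functions. We must show that $[B,A]=\dot A+\eta\Phi'$. From $[X,D\Pi]=i\Pi$ we get $[B,X]=-2L$. Let $\varrho=D\Pi(|u|^2)$, so that $D(|u|^2)=\varrho-\bar\varrho$ and $\Pi\varrho\Pi=\varrho\Pi$. The Leibniz rule gives
\begin{align*}
 [D^2,T]&=(D^2u)\Pi\bar u-u\Pi(D^2\bar u)+2[D,T_1]\,,\\
 [T_1,T]&=u\Pi(\varrho-\bar\varrho)\Pi\bar u=(\varrho u)\Pi\bar u-u\Pi(\overline{\varrho u})\,.
\end{align*}
In $[B,L]$ the terms containing $[D,T_1]$ cancel. With $[\Phi,D]=i\Phi'$, there remains $[B,L]=\kappa(\dot u\Pi\bar u+u\Pi\bar{\dot u})+\Phi'$, as required.

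For fixed $\Phi,g,h$, both sides of the identity are continuous in $u\in H^1$. Finally, the conditions $g,Ag\in\Sigma$ say that $g$ is in the domain of the generator of the group $e^{is(kX+\eta\eps D)}$ acting on $\Sigma$. The Schwartz class is dense and invariant under this group, so it is a core. Thus $g$ and $Ag$ can be approximated simultaneously in $\Sigma$, and likewise $h$ and $Ah$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:evol}]
Take a real $\psi\in C_c^\infty$ with $\psi(0)=1$, and put $\psi_n=\psi(\cdot/n)$ and $g=\psi_nu$. Then $g$ is bounded in $\Sigma$, Lipschitz in $\Sigma^*$, and
\[
 \p_tg=Bg+e\,,\qquad e=[\psi_n,B]u=O(1/n)\ \text{ in }L^2.
\]
Here we used that the symbol of $D\Pi$ is Lipschitz, so that $\|[\psi_n,D\Pi]\|=O(1/n)$. Thus $\frac d{dt}\|g\|^2=O(1/n)$, and the mass is conserved. It follows that $u$ is continuous in $L^2\cap L^\infty$.

Let $A=A_{a(t)}$ and $z\notin\R$. Put $m=(A-z)^{-1}g$ and $m_*=(A-\bar z)^{-1}g$. By the remark following \eqref{comm}, these vectors are bounded in $\Sigma$. They are continuous in $L^2$ with respect to $t$, hence weakly continuous in $\Sigma$. Marking with a prime the values at another time $t'$, we have
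\[
 \ps{m'}{g'}-\ps mg=\ps{m'}{g'-g}+\ps{g'-g}{m_*}-\ps{(A'-A)m'}{m_*}\,.
\]
As $u$ is Lipschitz in $\Sigma^*$, the function $\ps mg$ is Lipschitz. Its derivative is almost everywhere $\ps m{\p_tg}+\ps{\p_tg}{m_*}-\ps{\dot Am}{m_*}$. Since $Am=g+zm$ and $Am_*=g+\bar zm_*$, Lemma~\ref{lem:Lax} gives
\[
 \ps{\dot Am}{m_*}=\ps{Bg}{m_*}+\ps m{Bg}-\eta\ps{\Phi'm}{m_*}\,.
\]
Hence $\frac d{dt}\ps mg=\eta\ps{\Phi'm}{m_*}+O(1/n)$. Integrating and letting $n\to\infty$, we get
\[
 \Big[\omega\big((A-z)^{-1}\big)\Big]_0^t=\int_0^t\eta\;\omega\big((A-z)^{-1}\Phi'(A-z)^{-1}\big)\,d\tau\,.
\]
By \eqref{Laplace}, this is the Laplace transform in $s$ of \eqref{evol} written for $s\,a(t)$. Both sides of that identity are continuous in $s$ and grow at most linearly, so they are equal.
\end{proof}

We also need the following lemma, whose proof is postponed to the end of the section.

\begin{lemma}\label{lem:energy}
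Let $\kappa=1$. For $u\in H^1$ we have $\|\eps\p_xu\|^2+\|u\|_{L^6}^6\le C\|Lu\|^2$, with $C$ absolute. Every $H^1$ datum has a global solution. Every solution satisfies
\[
 \|Lu\|(t)\le\|Lu\|(0)+C_0\sqrt M\,|t|\,,\qquad C_0:=\|V'\|_{L^\infty}+M\|w'\|_{L^\infty}\,.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:Vlasov}]
The last assertion is part of Lemma~\ref{lem:energy}. For the others we may assume that $I$ is compact, by a diagonal argument.

\textit{Compactness.} The masses are bounded, hence so are the forces $(\Phi^\eps)'$. By \eqref{evol},
\[
 \big|\Omega^\eps(t;k,\eta)-\Omega^\eps(s;k,\eta+2k(t-s))\big|\le C|t-s|\,(|k|+|\eta|)\,.
\]
With $s=0$, this gives equicontinuity at $a=0$, uniformly in $t$. By \eqref{equi} and the same inequality, $\Omega^\eps$ is equicontinuous on compact subsets of $I\times\R^2$. Extract a locally uniformly convergent subsequence. By Proposition~\ref{prop:exp}, $u^\eps(t)$ has a phase density $f(t)$ for every $t$. It is narrowly continuous in $t$, because $\widehat f$ is continuous.

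\textit{The equation.} Fix $t$ and $a=(k,\eta)$. The measures $|u^\eps|^2dx$ converge narrowly to $\rho_f\,dx$, which has no atoms. So their distribution functions converge uniformly, and $(\Phi^\eps)'\to\Phi[\rho_f]'$ uniformly on $\R$. Define complex measures $\nu^\eps$ by
\[
 \int\varphi\,d\nu^\eps=\int_0^1\ps{\varphi\,W((1-r)a)u^\eps}{W(-ra)u^\eps}\,dr\,.
\]
They are bounded. They are tight by the Cauchy--Schwarz inequality and the first line of \eqref{equi}, used with $b=(k',0)$ and $k'$ small. By Lemma~\ref{lem:order},
\[
 \int e^{ik'x}d\nu^\eps=J\big(a,(k',0)\big)\longrightarrow\widehat f(t;k+k',\eta)\,.
\]
Thus $\int\varphi\,d\nu^\eps\to\iint\varphi(x)e^{i(kx+\eta\xi)}f$ for all bounded continuous $\varphi$. We can now pass to the limit in \eqref{evol} by dominated convergence:
\[
 \frac d{dt}\iint e^{i(kx+\eta(t)\xi)}f=-i\eta(t)\iint e^{i(kx+\eta(t)\xi)}\,\Phi[\rho_f]'\,f\,.
\]
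This is the Fourier transform of \eqref{Vlasov}.

\textit{Uniqueness.} We follow Dobrushin \cite{Do79}. Let $f$ be any solution as in the statement. If $\lambda=0$, its force is Lipschitz in $x$. Suppose instead that $f_0=0$ for $|\xi|>\xi_*$. The marginal $n=\int f\,dx$ satisfies $\p_tn=\p_\xi j$ with $|j|\le Cn$, so it vanishes for $|\xi|>\xi_*+C|t|$. Because $f\le1$, the density $\rho_f$ is bounded, and the force is again Lipschitz. In both cases $f(t)$ is the image of $f_0$ under the bi--Lipschitz flow $Z_t$ of $\dot x=2\xi$, $\dot\xi=-\Phi[\rho_f]'(x)$.

For two solutions $f,\tilde f$ put $\Delta(t)=\iint|Z_t-\tilde Z_t|f_0$, which is finite since the forces are bounded. The function $\int_{-\infty}^x(\rho_f-\rho_{\tilde f})$ has $L^1$ norm at most $\Delta$. Therefore
\[
 \|(w'-\lambda\sgn)*(\rho_f-\rho_{\tilde f})\|_{L^\infty}\le C\Delta\,,\qquad\|\sgn*(\rho_f-\rho_{\tilde f})\|_{L^1}\le2\Delta\,.
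\]
Since $\rho_{\tilde f}$ is bounded when $\lambda\neq0$, we get $\int|\Phi[\rho_f]'-\Phi[\rho_{\tilde f}]'|\,\rho_{\tilde f}\le C\Delta$. Thus $\Delta(t)\le C|\int_0^t\Delta|$, and $\Delta=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Pauli}, part (iii)]
Let $\mathcal F$ be the set of phase densities for $\kappa=1$. By a diagonal argument it is closed in $L^1$ for narrow convergence. By Theorem~\ref{thm:Vlasov} with $w=0$, it is invariant under the flow of $\dot x=2\xi$, $\dot\xi=-V'(x)$, for all times and all $V'\in W^{1,\infty}$.

Taking $V'=-\varphi/\tau$ during a time $\tau\to0$, we see that $\mathcal F$ is invariant under $(x,\xi)\mapsto(x,\xi+\varphi(x))$ for $\varphi\in W^{1,\infty}$. By almost everywhere approximation, the same holds for all measurable $\varphi$. Linear maps of this type and the free flow generate the rotation by $\pi/2$. So $\mathcal F$ is also invariant under all the maps $(x,\xi)\mapsto(x+\varphi(\xi),\xi)$.

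Consider a finite union of cells of a square grid. Translate its rows horizontally until no two cells share a column. The resulting set is of the form $\cD$, with $q$ and $S'$ piecewise constant. By part (ii) its indicator function is in $\mathcal F$, and hence so is that of the original set. Such indicator functions are narrowly dense in $\{f\in L^1;\,0\le f\le1\}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:energy}]
We use the gauge transform of \cite[Appendix C]{GL22}. Let $\rho=|u|^2$ and $v=u\exp(\frac i{2\eps}\int_{-\infty}^x\rho)$. Write $\Pi=\frac12(1+i\mathsf H)$. Then $|Lu|=|\eps\p_xv-\frac12v\mathsf H\rho|$. We have $\p_x\mathsf H=|D|$, and $\int(\Pi\rho)^3=0$ gives $3\int\rho(\mathsf H\rho)^2=\int\rho^3$. Hence
\[
 \|Lu\|^2=\mathcal E(v):=\eps^2\|\p_xv\|^2+\frac\eps2\ps{|D|\rho}\rho+\frac1{12}\int\rho^3\,.
\]
The first claim follows, as $|\eps\p_xu|\le|\eps\p_xv|+\frac12\rho^{3/2}$. In terms of $v$, the equation is
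\[
 i\eps\p_tv+\eps^2\p_x^2v=\big(\eps|D|\rho+\tfrac14\rho^2+\Phi[\rho]\big)v\,,
\]
as one checks with the conservation law $\p_t\rho+2\eps\p_x\im(\bar v\p_xv)=0$.

Replace $|D|$ by $|D|e^{-D^2/n}$ in this equation and in $\mathcal E$, and replace $\Phi$ by $\Phi_n=\int_0^x\one_{[-n,n]}\Phi'$. The nonlinearity becomes locally Lipschitz on $H^1$. The local solution $v_n$ obeys the same conservation law, and
\[
 \Big|\frac d{dt}\mathcal E_n(v_n)\Big|=2\eps\Big|\int\Phi_n'\im(\bar v_n\p_xv_n)\Big|\le2C_0\sqrt{M\mathcal E_n(v_n)}\,.
\]
So $v_n$ is global, and bounded in $H^1$ on bounded time intervals, uniformly in $n$. On such intervals $\p_tv_n$ is bounded in $H^{-1}_{\rm loc}$, and the conservation law keeps $|v_n|^2$ tight. A subsequence therefore converges in $L^2\cap L^\infty$, locally uniformly in time, and weakly in $H^1$. This is enough to pass to the limit in the equation.

Finally, let $u$ be any solution, and take the real part of \eqref{evol} with $k=0$. Since $\omega(\Phi')$ is real and $\|(e^{isL}-1)u\|\le|s|\,\|Lu\|$,
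\[
 \big|\re\Omega(t;0,\eta)-\re\Omega(0;0,\eta)\big|\le C_0\sqrt M\,\eta^2\,\Big|\int_0^t\|Lu\|\,d\tau\Big|\,.
\]
As $\eta\to0$, $2\eta^{-2}(M-\re\Omega(t;0,\eta))\to\|Lu\|^2(t)$. Gronwall's lemma gives the last claim.
\end{proof}

\section{Link with the multi--phase waves}\label{sec:waves}

This section proves Theorem~\ref{thm:waves} and Corollary~\ref{cor}, so $\kappa=1$ throughout. We fix $\ell>0$, and $\dist$ denotes the distance in $C([-\ell,\ell])$.

Let us first check that $1-\Theta_\theta$ is invertible. If $\Theta_\theta g=g$, then $g_0=0$ and $|b_{j-1}^Tg|=|g_j|$ for $j\ge1$. Comparing norms, $b_N^Tg=0$. If $g\neq0$, this gives $g^*\sB g=\sum_{j\ge1}\beta_{j-1}|g_j|^2<g^*\sA g$, contradicting $\sB\ge\sA$. Consequently $\cT(K)$ is compact, and for fixed $N$ it depends continuously on the endpoints of $K$.

By \eqref{exp} and \eqref{gamma}, near a point where $f(x_0,\cdot)=\one_K$, the spectral measure of $L$ in $u_\zeta$ concentrates on finitely many points. The next proposition shows that this forces $u$ to be a multi--phase wave. We write $\mu_\zeta$ for the probability measure $p_\zeta\,dx$.

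\begin{prop}\label{prop:local}
Consider a sequence of triples $(u,\eps,\zeta)$, with $u\in H^1$, $\zeta=x_0+i\delta$ and $\eps/\delta\to0$. Assume that $\int(|\eps\p_xu|^2+|u|^6)\,d\mu_\zeta$ is bounded. Assume also that the spectral measure of $L$ in $u_\zeta$ converges narrowly to $\sum_j\gamma_j^2\delta_{\alpha_j}$, with the notation \eqref{gamma} for a fixed set $K$, the sum being $0$ if $K=\emptyset$. Then, for all $\tau>0$,
\[
 \mu_\zeta\big\{x\,;\ \dist\big(u(x+\eps\,\cdot),\cT(K)\big)>\tau\big\}\longrightarrow0\,.
\]
\end{prop}

The proof is divided into two lemmas. Let $\cH^p(\mu_\zeta)$ be the Hardy space of the disc, transported to $\C_+$ by a M\"obius map sending $0$ to $\zeta$. As a set, it does not depend on $\zeta$. For $g\in L^1(\mu_\zeta)$ let
\[
 \cC g(y)=\frac1{2\pi i}\int_\R g(x)\Big(\frac1{x-y}-\frac1{x-\zeta}\Big)dx\,,\qquad y\in\C_+\,.
\]
On the disc, $\cC$ is the projection onto strictly positive frequencies. It fixes the functions of $\cH^1$ that vanish at $\zeta$, and it annihilates the conjugates of functions of $\cH^1$. By the theorems of Kolmogorov and M.~Riesz \cite[Chapter 4]{Du70}, it is bounded from $L^1(\mu_\zeta)$ to $\cH^{1/2}(\mu_\zeta)$, and from $L^p(\mu_\zeta)$ to $\cH^p(\mu_\zeta)$ for $1<p<\infty$. The bounds do not depend on $\zeta$.

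\begin{lemma}[An approximate Riccati equation]\label{lem:Riccati}
In the setting of Proposition~\ref{prop:local}, with $K\ne\emptyset$, there are locally $H^1$ functions $\phi:\R\to\C^{N+1}$ with $\int\phi\phi^*d\mu_\zeta=1$ and the following properties. Put $r=\cC(\bar u\phi)$ and $F=\cC(\phi\phi^*)$. Then
\begin{equation}\label{eigen}
 u=\gamma^T\phi+d\,,\qquad\eps D\phi=\sA\phi-ur+e\,,\qquad d,e\to0\ \text{ in }L^2(\mu_\zeta)\,.
\end{equation}
Moreover, in $\C_+$,
\begin{equation}\label{Riccati}
 r=F\gamma+o_1\,,\qquad\eps DF=[\sA,F]-r\big(\gamma^T(1+F)+o_2\big)+o_3\,,
\end{equation}
where $o_1,o_2,o_3\to0$ in $\cH^{1/2}(\mu_\zeta)$.
\end{lemma}

\begin{proof}
The map $\psi\mapsto\psi_\zeta$ is unitary from $L^2(\mu_\zeta)$ onto $L^2(\R)$, and
\[
 L\psi_\zeta=\Big(\eps D\psi+\frac{i\eps\,\psi}{x-\zeta}+u\,\cC(\bar u\psi)\Big)_\zeta\,.
\]
Choose disjoint bounded open intervals $I_j\ni\alpha_j$, and define $\psi_j$ by $(\psi_j)_\zeta=\one_{I_j}(L)u_\zeta\in H^1$. These functions are orthogonal in $L^2(\mu_\zeta)$. By hypothesis their norms tend to $\gamma_j$, while $u-\sum\psi_j\to0$ and $(L-\alpha_j)(\psi_j)_\zeta\to0$. Let $\phi$ be the column of the normalized $\psi_j$. As $\eps/\delta\to0$, we obtain \eqref{eigen}.

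Write $\bar u\phi=r+s$. Since $u\in L^\infty$, the entries of $r$ and of $s^*$ belong to $\cH^2$, and $r(\zeta)=0$. Inserting $u=\gamma^T\phi+d$, we find for their holomorphic extensions
\[
 r=F\gamma+\cC(\bar d\phi)\,,\qquad s^*=\int u\phi^*\,d\mu_\zeta+\cC(u\phi^*)=\gamma^T(1+F)+o_2\,,
\]
where $o_2=\int(d\,\phi^*)\,d\mu_\zeta+\cC(d\,\phi^*)$. On the real line, \eqref{eigen} gives
\[
 \eps D(\phi\phi^*)=[\sA,\phi\phi^*]-rs^*+sr^*+e\phi^*-\phi e^*\,.
\]
We apply $\cC$, which fixes $rs^*$ and annihilates $sr^*$. Since $\phi\phi^*/|x-\zeta|^2\in W^{1,1}(\R)$, an integration by parts yields $\cC(D(\phi\phi^*))=DF-DF(\zeta)$. Finally, $|DF(\zeta)|\le C/\delta$. This proves \eqref{Riccati}, the errors being small by Kolmogorov's theorem.
\end{proof}

\begin{lemma}[Solving the Riccati equation]\label{lem:rigid}
Let $\phi:\R\to\C^{N+1}$ be locally absolutely continuous, and put $U=\gamma^T\phi$. Let $F$ be a holomorphic matrix function on $\C_+$ such that
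\[
 DF=[\sA,F]-F\gamma\gamma^T(1+F)\,,\qquad1+F+F^*\ge0\,.
\]
Assume that, almost everywhere on $\R$, $1+F+F^*$ has the boundary value $\phi\phi^*$, $F\gamma$ has a boundary value $r$, and $D\phi=\sA\phi-Ur$. Then $U\in\cT(K)$.
\end{lemma}

\begin{proof}
The Hermitian part of $1+F$ is at least $\frac12$, so we may define $\Theta=1-(1+F)^{-1}$. Then $\Theta=(1-\Theta)F$, and
\[
 1-\Theta\Theta^*=(1-\Theta)(1+F+F^*)(1-\Theta)^*\ge0\,,\qquad D\Theta=(1-\Theta)(DF)(1-\Theta)=\sA\Theta-\Theta\sB\,.
\]
By the second identity, $\Theta_{jk}(y):=e_j^T\Theta(y)b_k$ is a constant multiple of $e^{i(\alpha_j-\beta_k)y}$. By the first, it is bounded in $\C_+$. Hence $\Theta_{jk}=0$ unless $\alpha_j>\beta_k$, that is, unless $k<j$.

On the real line, $1-\Theta\Theta^*=hh^*$ with $h=(1-\Theta)\phi$, and so $|h|\le1$. Row $0$ of $(\Theta_{jk})$ vanishes, so $|h_0|=1$ and $h=h_0e_0$. Thus rows $1,\dots,N$ are orthonormal. The matrix being strictly lower triangular, induction on $j$ shows that row $j$ has a single nonzero entry, of modulus one, in column $j-1$. In other words, $\Theta(y)=\Theta_{\theta+y\mathbf k}$ for some $\theta_1,\dots,\theta_N$.

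Lastly, $(1-\Theta)r=\Theta\gamma$ on $\R$, and therefore
\[
 Dh=-(\sA\Theta-\Theta\sA-\Theta\gamma\gamma^T)\phi+(1-\Theta)\sA\phi-U\,\Theta\gamma=\sA h\,.
\]
So $h=e^{i(\theta_0+\alpha_0y)}e_0$ for some $\theta_0$, and $U=\gamma^T(1-\Theta)^{-1}h=U_K(\theta+y\mathbf k)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Suppose that, along a subsequence, the set in the statement has measure bounded below. For $g\ge0$ and $\eps\le\delta$, the semigroup property of the Poisson kernel gives
\[
 \iint g(x+\eps y)\,d\mu_i(y)\,d\mu_\zeta(x)=\int g\,d\mu_{\zeta+i\eps}\le2\int g\,d\mu_\zeta\,.
\]
Given a fixed finite number of functions $g$, Markov's inequality thus provides a point $x_*$ of our set such that
\begin{equation}\label{choice}
 \int g(x_*+\eps y)\,d\mu_i(y)\le C\int g\,d\mu_\zeta
\end{equation}
for each of them. We include $|\eps\p_xu|^2$ and $|u|^6$ in the list. Then a subsequence of $u(x_*+\eps\,\cdot)$ converges locally uniformly to a function $U$, and $\dist(U,\cT(K))\ge\tau$. If $K=\emptyset$, we include $|u|^2$ and get $U=0$, a contradiction.

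Otherwise we use Lemma~\ref{lem:Riccati}. By H\"older's inequality and the theorem of M.~Riesz, $r$ is bounded in $L^{3/2}(\mu_\zeta)$. By \eqref{eigen}, $\eps D\phi$ is then bounded in $L^{6/5}(\mu_\zeta)$. We require \eqref{choice} also for
\[
 |\phi|^2,\quad|\eps D\phi|^{6/5},\quad|r|^{3/2},\quad|d|^2,\quad|e|^2,\quad|F|^{1/2},\quad|o_j|^{1/2}\ \ (j=1,2,3)\,.
\]
In the variable $y=(x-x_*)/\eps$, and along a subsequence, $\phi$ converges locally uniformly on $\R$. Further, $r$ converges weakly in $\cH^{3/2}(\mu_i)$, $F$ converges locally uniformly in $\C_+$, and the $o_j$ tend to $0$ locally uniformly in $\C_+$. We keep the same letters for the limits. By \eqref{eigen} and \eqref{Riccati}, we have $U=\gamma^T\phi$, $r=F\gamma$, and the two differential equations of Lemma~\ref{lem:rigid}.

Before the limit, $1+F+F^*$ is the Poisson integral of $\phi\phi^*$. The nonnegative matrix measures $\phi\phi^*\mu_i$ are bounded. Along a subsequence they converge on $\R\cup\{\infty\}$ to the measure $\phi\phi^*\mu_i$ of the limit, plus a nonnegative mass at $\infty$. This mass adds a multiple of $\im y$ to the Poisson integral. So the limit $1+F+F^*$ is nonnegative and has the boundary value $\phi\phi^*$. Lemma~\ref{lem:rigid} gives $U\in\cT(K)$, a contradiction.
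\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:waves}]
Fix $\tau>0$, and let $\cO^\eps$ be the set of $x\in\cO$ at which the left side of \eqref{local} exceeds $2\tau$. It suffices to show that every weak--$*$ limit point $\vartheta$ of $\one_{\cO^\eps}$ in $L^\infty$ vanishes on $\cO$. By Lemma~\ref{lem:energy}, we may assume that $(|\eps\p_xu^\eps|^2+|u^\eps|^6)\,dx$ converges vaguely to a finite measure $\mathfrak e$.

The map $x\mapsto\cT(K_x)$ is measurable, with values in the separable space of compact subsets of $C([-\ell,\ell])$ with the Hausdorff distance. So almost every $x_0\in\cO$ has the following properties:
\begin{itemize}
\item it is a Lebesgue point of $\vartheta$ and of $x\mapsto f(x,\cdot)\in L^1(\R)$;
\item $\sup_{\delta>0}\int p_{x_0+i\delta}\,d\mathfrak e<\infty$;
\item it is a density point of the set of $x\in\cO$ such that $\cT(K_x)$ is within $\tau$ of $\cT(K_{x_0})$.
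\end{itemize}
Fix such a point, and let $K=K_{x_0}$ and $\zeta=x_0+i\delta$. As $\delta\to0$, the right side of \eqref{exp} tends to
\[
 \exp\int_K\frac{d\xi}{\xi-z}=1+\sum_j\frac{\gamma_j^2}{\alpha_j-z}\,.
\]
Also $\lim_{\delta\to0}\lim_{\eps\to0}\|u^\eps_\zeta\|^2=|K|=\sum\gamma_j^2$. Take $\delta_n\to0$, and then $\eps_n\to0$ fast enough. The hypotheses of Proposition~\ref{prop:local} hold, and $\mu_{\zeta_n}(\cO^{\eps_n})\to\vartheta(x_0)$. By that proposition and the third property, $\mu_{\zeta_n}(\cO^{\eps_n})\to0$. Hence $\vartheta(x_0)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
The set $\cD$ is bounded in $\xi$. Theorems~\ref{thm:Pauli} and~\ref{thm:Vlasov} give the phase density $\one_{\cD_t}$, with $\cD_t=Z_t(\cD)$, and the narrow convergence.

The boundary of $\cD_t$ is contained in the image under $Z_t$ of the graphs of $S'$ and $S'+|q|^2$. Along each graph, the first component of $Z_t$ is a locally absolutely continuous function of $x$, which differs from $x$ by a bounded amount. By Banach's indicatrix theorem it takes almost every value finitely many times. So almost every section of $\cD_t$ is a finite union of intervals.

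The norm $\|Lu^\eps\|$ is bounded at time $0$, hence at time $t$ by Lemma~\ref{lem:energy}. Theorem~\ref{thm:waves} therefore applies. Where $K_x$ is empty or a single interval, all $U\in\cT(K_x)$ satisfy $|U|^2=|K_x|$, so $|u^\eps(t)|^2$ converges there locally in measure. It is tight and bounded in $L^3$, so it converges there in $L^1$.
\end{proof}

\end{document}
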